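\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}\newcommand{\HH}{\mathbb H}\newcommand{\eps}{\epsilon}
\newcommand{\br}[1]{\langle #1\rangle}\newcommand{\A}{\bar{\mathbf A}}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\osc}{\operatorname{osc}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}\newtheorem{cor}[thm]{Corollary}\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}\newtheorem{defn}[thm]{Definition}\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{On the averaged Green's function of a non-elliptic equation with random coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the operator $\nabla^*a\nabla$ on $\Z^d$, $d\ge2$, with real i.i.d.\ conductances that take both signs. Their density may be any Schwartz function that is positive at zero, for instance any Gaussian. Although the equation is not elliptic, we prove that its averaged Green's function obeys a limiting absorption principle and belongs to a deterministic \emph{elliptic} operator. The coefficient of this operator is a complex convolution kernel with decay rate $-3d+\eps$, the rate that Kim and Lemm found for small perturbations of the Laplacian. As an application, the effective conductivity of the lossless network has a strictly positive imaginary part and is smooth in the spectral parameter. The main new tool is an exact identity between averages over the sign-changing medium and averages over a dissipative one.
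\end{abstract}

\section{Introduction}

The Green's function of a random divergence-form operator $\nabla^*a\nabla$ becomes more regular when it is averaged. For uniformly elliptic stationary coefficients, Conlon--Naddaf \cite{CN} and Delmotte--Deuschel \cite{DD} showed that two derivatives of the average decay as they do for the Laplacian. For i.i.d.\ coefficients $a=1+\delta\sigma$ with $|\sigma|\le1$ and $\delta$ small, Bourgain \cite{B}, building on an idea of Sigal, proved that the average is the Green's function of an operator $\nabla^*\A\nabla$, where $\A$ is a convolution with $|\A(x)|\le C|x|^{-2d+\eps}$. Kim and Lemm \cite{KL} improved this to
\begin{equation}\label{eq:KL}
|\A(x)|\le C|x|^{-3d+\eps}.
\end{equation}
Their bound means that averaged solutions can be homogenized almost to order $2d$, four times further than individual solutions \cite{DGL}.

It is then natural to ask how far in $\delta$ this picture extends. The Bourgain--Spencer conjecture, as discussed in \cite{DGL,DLP}, predicts \eqref{eq:KL} throughout the elliptic range $\delta<1$. In that range Duerinckx \cite{D} obtained homogenization of averages almost to order $d$. For small $\delta$, the theory was carried to the continuum in \cite{DLP}, and Bhagwati and Lemm \cite{BL} recently removed the $\eps$ and showed that $-3d$ is sharp.

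For $\delta>1$ the coefficient can change sign, and the energy estimate on which all of this work rests is lost. Such equations model metal--dielectric composites and networks of inductors and capacitors. Dykhne \cite{Dy} deduced from planar duality that a self-dual network of such lossless elements should absorb energy. The underlying resonances have been studied numerically and by random matrix methods; see, e.g., \cite{JL,F}. For periodic inclusions, homogenization is known at negative contrasts that avoid the resonances \cite{BDT}. Absorption by random resonators was derived in \cite{BBM} for a high-contrast model, with the damping removed after homogenization. For i.i.d.\ networks, the spectral representation of the effective conductivity \cite{Be,GP} provides boundary values at almost every real spectral parameter. It does not treat a given parameter, nor does it allow one to remove the damping before passing to large scales.

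We prove that \eqref{eq:KL} does not require ellipticity. It holds for Gaussian conductances of any mean and variance. It also holds for $a=1+\delta\sigma$ with any $\delta>1$, if $\sigma$ has a smooth density that is supported in $[-1,1]$ and positive on $(-1,1)$. To our knowledge, no quantitative homogenization result was previously available in this regime, apart from the exactly solvable Cauchy law.

The rest of this section states the results and explains the proof. Section \ref{sec:pre} collects basic estimates for a class of dissipative media. Section \ref{sec:main} proves the main theorems from the representation in Theorem \ref{thm:hidden}, which is established in Section \ref{sec:hidden}. The Appendix contains the proofs of Corollary \ref{cor:GF} and of two technical lemmas.

\medskip
\textbf{Notations.} A vector field is a function on the edges $\{x,x+e_j\}$ of $\Z^d$. The gradient $\nabla u$ takes the value $u(x+e_j)-u(x)$ on such an edge, $\nabla^*$ is its adjoint, and $-\Delta=\nabla^*\nabla$. We write $\|\cdot\|$ for $\ell^2$ norms and operator norms, $\br{\cdot,\cdot}$ for the inner product (linear on the right), and $(g,f)=\sum gf$ for the bilinear pairing. For $x\in\Z^d$ we put $|x|=\max_j|x_j|$ and $\br x=1+|x|$. A site is even or odd according to the parity of $\sum_jx_j$. The open upper half-plane is $\HH$. We write $O(N^{-\infty})$ for a quantity that is $O(N^{-k})$ for every $k$.

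\subsection{Statement of main results}

Let $d\ge2$. Attach to the edges i.i.d.\ real conductances $a_e$ whose density $\rho$ satisfies
\begin{equation}\label{eq:A}
\rho\text{ is a Schwartz function},\qquad \rho(0)>0.
\end{equation}
Let $D_R$ consist of the odd sites of $[-R,R]^d$ and their neighbors. For complex conductances $b$, let $G^R[b]$ be the inverse of $\nabla^*b\nabla$ on $D_R$ with zero values outside, whenever it exists. It does exist for $b=a+z$ with $z\in\HH$, and $\Im z$ plays the role of a damping.

\begin{thm}[Main result]\label{thm:main}
Assume \eqref{eq:A}. There are a convolution operator $\A$ on vector fields and a constant $c>0$ such that, for every $\eps>0$,
\begin{equation}\label{eq:main}
\Im\br{f,\A f}\ge c\|f\|^2,\qquad |\A(x)|\le C_\eps\br x^{-3d+\eps},
\end{equation}
and such that $\mathcal L=\nabla^*\A\nabla$ satisfies
\begin{equation}\label{eq:LAP}
\E\big[\nabla G^R[a+z]\nabla^*\big]\longrightarrow\nabla\mathcal L^{-1}\nabla^*\qquad(R\to\infty,\ \HH\ni z\to0)
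\end{equation}
in the weak operator topology. No relation between $R$ and $z$ is required. The symbol of $\mathcal L$ is $\bar a\,\xi\cdot\xi+O(|\xi|^4)$, where $\Im\bar a>0$.
\end{thm}

The strict inequality $\Im\bar a>0$ is Dykhne's absorption phenomenon, here in every dimension $d\ge2$ and without self-duality.

\begin{cor}[Asymptotics of the averaged Green's function]\label{cor:GF}
Let $d\ge3$ and let $G_\Delta$ be the Green's function of $-\Delta$. In the limit \eqref{eq:LAP}, $\E\,G^R[a+z](x,y)$ converges to a function $G(x-y)$, and
\[
G(x)=\bar a^{-1}G_\Delta(x)+O(\br x^{-d}),\qquad |\nabla^\alpha G(x)|\le C\br x^{2-d-|\alpha|}
\]
for all multi-indices $\alpha$ of order $|\alpha|\le d+1$.
\end{cor}

We also control the dependence on the spectral parameter. Put $\mathcal Z=\HH\cup\{t\in\R:\rho(-t)>0\}$.

\begin{thm}\label{thm:smooth}
Let $\rho$ be a Schwartz density. For each $z_*\in\mathcal Z$, the conclusions of Theorem \ref{thm:main} hold for the limit $z\to z_*$, with an effective conductivity $\bar a(z_*)$. The function $\bar a$ is holomorphic on $\HH$, and it is continuous on $\mathcal Z$ together with all its derivatives. If $\rho$ is Gaussian, $\bar a$ continues holomorphically across the whole real axis.
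\end{thm}

\begin{rmk}
\begin{itemize}
\item[(i)] For bounded $a$ and $z\in\HH$, testing against slowly varying data identifies $\bar a(z)$ with the classical homogenized coefficient of $a+z$. That coefficient equals $z+\E a-\int(t+z)^{-1}d\tau(t)$ for a positive spectral measure $\tau$ \cite{GP}. Thus $\tau$ has a smooth, strictly positive density on $\{\rho>0\}$.
\item[(ii)] In the same setting, the corrector $\phi_z$ satisfies $\Im\bar a(z)=\Im z\cdot\E|e_1+\nabla\phi_z|^2$. Its energy therefore diverges like $1/\Im z$ in the limit \eqref{eq:LAP}.
\item[(iii)] Proposition \ref{prop:key} below applies in particular to uniformly elliptic i.i.d.\ conductances, and gives \eqref{eq:KL} for them at every contrast.
\end{itemize}
\end{rmk}

\subsection{Outline of the argument}

The Green's function is a bounded holomorphic function of each conductance in $\HH$. Averaging a conductance over the standard Cauchy law therefore amounts to replacing it by $i$, as in Lloyd's model \cite{L}. For a law with light tails, no such replacement can be made edge by edge, because any mass inside $\HH$ produces a Cauchy tail on $\R$.

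We work instead with the \emph{star} of an even site, meaning the $n=2d$ edges that meet there. The stars partition the edge set. If $n-1$ edges of a star have conductance $i$, then by Kirchhoff's law any current through the last edge is dissipated in the others. The last conductance may thus move into the \emph{lower} half-plane, and the Green's function stays holomorphic in a full neighborhood of infinity. This extra room lets us cancel the Cauchy tails. It leads to the following notion of ellipticity.

\begin{defn}\label{def:coercive}
Let $0<\lambda\le1$ and $r\in\R$. We call $b\in\C^n$ \emph{$(\lambda,r)$-coercive} if $\max_j|b_j|\le1/\lambda$ and
\begin{equation}\label{eq:coercive}
\Re\sum_jb_j|p_j|^2\ge\lambda\sum_j|p_j|^2+r\Big|\sum_jb_jp_j\Big|^2\qquad\text{for all }p\in\C^n.
\end{equation}
\end{defn}

The last term vanishes when Kirchhoff's law holds at the center of the star.

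\begin{thm}[Hidden ellipticity]\label{thm:hidden}
Assume \eqref{eq:A}. There are $z_0,\lambda_0\in(0,\frac12]$ and i.i.d.\ triples $(c_x,\lambda_x,r_x)\in\C^n\times(0,1]\times\R$, indexed by the even sites, with these properties.
\begin{itemize}
\item[(i)] All moments of $1/\lambda_x$ are finite. The variable $r_x$ is bounded, it vanishes when $\lambda_x<\lambda_0$, and $\E r_x\ge0$.
\item[(ii)] The vector $-i(c_x+z)$ is $(\lambda_x,r_x)$-coercive if $|z|\le z_0$ and $\Im z\ge-\lambda_x$.
\item[(iii)] The medium $c$ that equals $c_x$ on the star of $x$ satisfies
\[
\E\,G^R[a+z]=\E\,G^R[c+z]\qquad\text{for all }R\text{ and all }z\in\HH\text{ with }|z|\le z_0.
\]
\end{itemize}
\end{thm}

The medium $c$ is complex, degenerate and far from constant, so the perturbative results above do not apply to it. We first resum all scales below a length $N$ by means of a massive resolvent. Concentration of measure makes the remaining randomness small, of order $N^{-\gamma}$ for some $\gamma>0$. This step follows ideas of Naddaf--Spencer \cite{NS} and Gloria--Otto \cite{GO}. We then run Bourgain's series in the remaining randomness, with $N$ a small power of $|x|$. Only finitely many terms are needed, and they can be estimated in absolute value. As in \cite{KL}, the exponent $3d$ comes from three long steps in every contributing path.

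\subsection{Related questions}

We do not remove the $\eps$ in \eqref{eq:main}. Our construction uses both parts of \eqref{eq:A}, so it leaves open the uniform law and purely two-valued networks. It does cover any bounded law after the addition of an arbitrarily small Gaussian noise. It also needs independent conductances on the edges, whereas \cite{B,KL} mainly consider one scalar per site.

\section{Preliminaries}\label{sec:pre}

Let $M,\Lambda\ge1$. We call a random medium $b$ \emph{$(M,\Lambda)$-admissible} if its stars $b_x$ carry marks $\lambda_x,r_x$ such that the triples $(b_x,\lambda_x,r_x)$ are i.i.d., $b_x$ is $(\lambda_x,r_x)$-coercive, and
\[
\lambda_x\ge1/\Lambda,\qquad |r_x|\le M,\qquad \E\lambda_x^{-3d}\le M,\qquad \E r_x\ge0 .
\]
Throughout this section $b$ is admissible. Constants may depend on $d$ and $M$, but not on $\Lambda$. Sums over stars are indexed by even sites, and $|p|_x$ is the $\ell^2$ norm of a vector field on the star of $x$. Orienting the edges away from $x$ turns \eqref{eq:coercive} into
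\begin{equation}\label{eq:G}
\Re\sum_{e\ni x}b_e|p(e)|^2\ge\lambda_x|p|_x^2+r_x|\nabla^*(bp)(x)|^2 .
\end{equation}

\subsection{Invertibility}

Let $K=\nabla(-\Delta)^{-1}\nabla^*$. It is the orthogonal projection onto the closure $\mathcal H$ of the gradients of finitely supported functions. Define
\[
\Gamma^R=\nabla G^R[b]\nabla^*,\qquad \Gamma_\mu=\nabla(\mu+\nabla^*b\nabla)^{-1}\nabla^*\quad(\mu>0),\qquad \Gamma_0=(Kb|_{\mathcal H})^{-1}K .
\]
For $b=1$ we denote these operators by $K^R$, $K_\mu$ and $K_0=K$.

\begin{lm}\label{lm:inv}
Let $0\le\mu\le1/(4M)$. For each realization, $\Gamma^R$ and $\Gamma_\mu$ exist and have norm at most $C\Lambda$, and $\Gamma^R\to\Gamma_0$ weakly. If $\mu>0$ and $(\mu+\nabla^*b\nabla)u=\nabla^*f$, then $\sqrt\mu\|u\|\le C\Lambda\|f\|$. The bound on $\Gamma^R$ does not use the upper bound on $|b|$.
\end{lm}

\begin{proof}
Suppose $(\mu+\nabla^*b\nabla)u=h$ with $u\in\ell^2$ and $\mu>0$. Testing with $u$ and using \eqref{eq:G} gives
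\[
\mu\|u\|^2+\Lambda^{-1}\|\nabla u\|^2\le|\br{u,h}|+2M\big(\|h\|^2+\mu^2\|u\|^2\big).
\]
The last term can be absorbed, so the operator is bounded below. So is its adjoint, which is its complex conjugate, and hence it is invertible. Taking $h=\nabla^*f$ gives the stated bounds.

The same computation applies on $D_R$ with $\mu=0$. Indeed, the equation holds at every even site in $D_R$, while $\nabla u$ vanishes on the star of every other even site. A weak limit point $p$ of $\Gamma^Rf$ lies in $\mathcal H$ and satisfies $\nabla^*(bp-f)=0$, that is, $Kbp=Kf$. Such a $p$ is unique by \eqref{eq:G}. This constructs $\Gamma_0$ and proves the convergence.
\end{proof}

Put $V=b-1$. For any of the pairs $(K,\Gamma)$ above, the resolvent identity shows that $1+KV$ is invertible. We set
\begin{equation}\label{eq:UT}
U=(1+KV)^{-1}=1-\Gamma V,\qquad T=VU .
\end{equation}
These operators carry the same index as $\Gamma$. They satisfy $U=1-KT$, $\Gamma=UK$, $\|U\|\le C\Lambda^2$ and $\|T\|\le C\Lambda^3$.

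\subsection{The averaged coefficient}

A bar over a random operator or field denotes its expectation. Averaged operators on $\Z^d$ commute with even translations. Viewing vector fields as $\C^n$-valued functions on the even lattice, we regard such operators as matrix Fourier multipliers. The next lemma takes the place of the Feshbach--Schur formula.

\begin{lm}\label{lm:avg}
There is $\mu_0=\mu_0(d,M)>0$ such that $\bar U_\mu$ is invertible for $0\le\mu\le\mu_0$. The operators $\Sigma_\mu=\bar T_\mu\bar U_\mu^{-1}$ and $B_\mu=1+\Sigma_\mu$ satisfy
\[
\|\bar U_\mu^{-1}\|+\|B_\mu\|\le C,\qquad \Re\br{f,B_\mu f}\ge c\|f\|^2,\qquad \bar\Gamma_0=(KB_0|_{\mathcal H})^{-1}K .
\]
\end{lm}

\begin{proof}
For deterministic $f$, let $p=U_\mu f$ and $q=bp$. If $\mu>0$, then $p=f+\nabla u$ with $\mu u+\nabla^*q=\nabla^*f$. Writing $u'=u-\bar u$, we get $p-\bar p=\nabla u'$ and $\nabla^*(q-\bar q)=-\mu u'$. Hence $\E\br{p,q}=\br{\bar p,\bar q}-\mu\E\|u'\|^2$, and \eqref{eq:G} yields
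\[
\Re\br{\bar p,\bar q}\ge\mu\E\|u'\|^2+\E\sum_x\lambda_x|p|_x^2+\E\sum_xr_x|\nabla^*\bar q(x)-\mu u'(x)|^2 .
\]
This also holds for $\mu=0$ without the terms containing $u'$, since then $p-\bar p\in\mathcal H$ and $q-\bar q\perp\mathcal H$.

Expand the last square. Since $\nabla^*\bar q$ is deterministic and $\E r_x\ge0$, the last sum is at least $-C\mu\|\bar q\|^2-\mu\E\|u'\|^2$. By Cauchy--Schwarz and $\E\lambda_x^{-3}\le M$, we also have $\|\bar p\|^2+\|\bar q\|^2\le2M\,\E\sum_x\lambda_x|p|_x^2$. For small $\mu$ it follows that
\[
\Re\br{\bar p,\bar q}\ge c\big(\|\bar p\|^2+\|\bar q\|^2\big).
\]
In particular $\|\bar q\|\le C\|\bar p\|$. As $f=\bar p+K_\mu(\bar q-\bar p)$, the operator $\bar U_\mu$ is bounded below. Being a square matrix multiplier, it is invertible. The bounds on $B_\mu$ follow from $\bar q=B_\mu\bar p$. Finally, if $\mu=0$ and $f\in\mathcal H$, then $\bar p=\bar\Gamma_0f\in\mathcal H$ and $K\bar q=f$.
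\end{proof}

\subsection{Changing the medium}

If $b'$ is a second configuration with the same deterministic bounds, then
\begin{equation}\label{eq:diff}
(g,(T-T')f)=(Ug,(V-V')U'f),\qquad U'=U+\Gamma'(V-V')U .
\end{equation}
Let $\osc_x$ denote the oscillation over all choices of the star of $x$ that obey these bounds. By \eqref{eq:diff},
\begin{equation}\label{eq:osc}
\osc_x(g,Tf)\le C\Lambda^3|Ug|_x|Uf|_x .
\end{equation}

\begin{lm}\label{lm:compare}
Let $b,b'$ be $(M,\Lambda)$-admissible. Suppose that $b_x$ and $b'_x$ can be coupled so as to differ with probability $t$. Then, for every $R$,
\[
\|\E\Gamma^R[b]-\E\Gamma^R[b']\|+\|B_0[b]-B_0[b']\|\le C\Lambda^{10}t .
\]
\end{lm}

\begin{proof}
Draw each star independently from the second law with probability $s$, and from the first law otherwise. For finitely supported $f,g$, the quantity $(g,T^Rf)$ depends on finitely many stars. By \eqref{eq:osc},
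\[
\Big|\frac d{ds}\E(g,T^Rf)\Big|\le t\sum_x\E\osc_x(g,T^Rf)\le C\Lambda^7t\|f\|\|g\| .
\]
So the two versions of $\bar T^R$ differ by at most $C\Lambda^7t$. By weak convergence, so do those of $\bar T_0$. Now use $U=1-KT$, $\Gamma=UK$ and Lemma \ref{lm:avg}.
\end{proof}

\section{Proof of the main result}\label{sec:main}

\subsection{The key estimate}

\begin{prop}[Key estimate]\label{prop:key}
For $M\ge1$ and $\eps>0$ there are $\kappa_0,C>0$ such that every $(M,\Lambda)$-admissible medium satisfies
\[
|B_0(x,y)|\le C\br{x-y}^{-3d+\eps}\qquad\text{whenever }\Lambda\le|x-y|^{\kappa_0}.
\]
\end{prop}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:smooth} assuming Proposition \ref{prop:key} and Theorem \ref{thm:hidden}]
For dyadic $\Lambda\ge1/\lambda_0$, form $c^\Lambda$ by replacing each triple that has $\lambda_x<1/\Lambda$ with $((i,\dots,i),\frac12,0)$. For $z$ in
\[
\Omega_\Lambda=\{|z|<z_0,\ \Im z>-1/\Lambda\},
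\]
the medium $-i(c^\Lambda+z)$ is $(M,\Lambda)$-admissible, with $M$ independent of $\Lambda$ and $z$. Its averaged coefficient $B^\Lambda(z)$ is holomorphic on $\Omega_\Lambda$. By Theorem \ref{thm:hidden}(i) and Lemma \ref{lm:compare},
\[
\sup_{\Omega_{2\Lambda}}\|B^{2\Lambda}-B^\Lambda\|=O(\Lambda^{-\infty}).
\]
Cauchy's estimates show that $B^\Lambda$ converges in norm, with all its derivatives, on the half-disc $\Omega=\{|z|\le z_0/2,\ \Im z\ge0\}$. The limit $B$ is coercive by Lemma \ref{lm:avg}, and $\|B-B^\Lambda\|=O(\Lambda^{-\infty})$. For large $|x-y|$, apply Proposition \ref{prop:key} with the largest dyadic $\Lambda\le|x-y|^{\kappa_0}$. This gives $|B(z)(x,y)|\le C_\eps\br{x-y}^{-3d+\eps}$ on $\Omega$.

Next, Theorem \ref{thm:hidden}(iii), bounded convergence and Lemma \ref{lm:compare} give
\[
\|\E\Gamma^R[a+z]-\E\Gamma^R[c^\Lambda+z]\|=O(\Lambda^{-\infty}),
\]
uniformly in $R$ and in $z\in\Omega\cap\HH$. For fixed $\Lambda$, the second operator is Lipschitz in $z$ uniformly in $R$. As $R\to\infty$ it converges weakly to $-i(KB^\Lambda(z)|_{\mathcal H})^{-1}K$. Consequently, for every $z_*\in\Omega$,
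\begin{equation}\label{eq:joint}
\E\Gamma^R[a+z]\to(iKB(z_*)|_{\mathcal H})^{-1}K\qquad\text{weakly, as }R\to\infty,\ z\to z_* .
\end{equation}

We now restore the symmetries. For $z_*\in\HH$, Lemma \ref{lm:compare} shows that the limit in \eqref{eq:joint} is also the limit of $\E\Gamma_0[a1_{|a|\le\Lambda}+z_*]$ as $\Lambda\to\infty$. Hence $\nabla^*B(z_*)\nabla$ commutes with every lattice symmetry. By continuity this holds on all of $\Omega$. Let $\A(z)$ be the mean of $iB(z)$ and its translate by $e_1$. It is a convolution operator on $\Z^d$ with $\nabla^*\A(z)\nabla=i\nabla^*B(z)\nabla$, and at $z=0$ it satisfies \eqref{eq:main} and \eqref{eq:LAP}.

The symbol of $\A(z)$ is $C^3$ by its kernel bound. Lattice symmetry then gives the stated expansion of the symbol of $\mathcal L$, and coercivity gives $\Im\bar a>0$. Here $\bar a(z)$ is the $(1,1)$ entry of the symbol of $\A(z)$ at $\xi=0$. This entry is a bounded linear functional on multipliers with continuous symbol, so $\bar a$ inherits the regularity of $B$ in $z$.

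Other real points $z_*\in\mathcal Z$ are handled by translating $a$. Near $z_*\in\HH$, the same argument applies on a full disc with $c=a+z_*$ and $r_x=0$. The assertion about Gaussians is proved in Section \ref{sec:gauss}.
\end{proof}

\subsection{Decomposition into blocks}

\textbf{Preparations.} Fix $0<\eps<1$ and an integer $m\ge1$. Let $N$ be a large power of two, and put
\[
\Lambda=N^\kappa,\qquad \mu=\Lambda^8N^{-2},
\]
where $\kappa>0$ is small and is chosen last. Let $b$ be $(M,\Lambda)$-admissible. We write $X\lessapprox Y$ if $X\le C\Lambda^{C'}Y$, with $C'=C'(d,m)$ and $C=C(d,M,m,\eps,\kappa)$.

For $v\in\Z^d$, the block $Q_v$ is the union of the stars centered in $Nv+[0,N)^d$. For an operator $X$ we put $\|X\|_{v,w}=\|1_{Q_v}X1_{Q_w}\|$.

\begin{prop}[Reduction]\label{prop:block}
There is $\gamma=\gamma(d,M)>0$ such that, for all $m$ and $\eps$ and all sufficiently small $\kappa$,
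\[
\|\Sigma_0\|_{v,w}\lessapprox\br{v-w}^{-3d+\eps}+N^{-m\gamma/2}.
\]
\end{prop}

\begin{proof}[Proof of Proposition \ref{prop:key} assuming Proposition \ref{prop:block}]
Since $\|B_0\|\le C$, we may suppose that $|x-y|$ is large. Choose $m\ge6d/(\gamma\eps)$, and then $\kappa$ so small that $\Lambda^{C'}\le N$. Take $|x-y|^\eps\le N<2|x-y|^\eps$ and $\kappa_0=\kappa\eps$. Admissibility persists when $\Lambda$ is increased, so Proposition \ref{prop:block} applies. It gives $|B_0(x,y)|\le C|x-y|^{-3d+(3d+2)\eps}$. Now rename $\eps$.
\end{proof}

From here on, $U$ and $T$ stand for $U_\mu$ and $T_\mu$. We first show that they are local on the scale of the blocks.

The symbol of $K_\mu$ is bounded and holomorphic for $|\Im\xi|\le c\sqrt\mu$. Conjugation by $e^{\eta\cdot x}$ therefore changes $K_\mu$ by $O(|\eta|/\sqrt\mu)$, and it leaves $V$ unchanged. By \eqref{eq:UT}, a Neumann series and analytic continuation from imaginary $\eta$, the conjugate of $U$ has norm at most $C\Lambda^2$ when $|\eta|\le c\Lambda^{-3}\sqrt\mu=c\Lambda/N$. Hence
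\begin{equation}\label{eq:CT}
\|U\|_{v,w}+\|T\|_{v,w}\lessapprox e^{-c\Lambda|v-w|}\qquad(|v-w|\ge2).
\end{equation}
Let $\tilde Q_v$ be the union of the blocks $Q_w$ with $|w-v|\le1$, and let $\mathcal F_v$ be generated by the stars in $\tilde Q_v$. Define
\[
W_v=\E\big[1_{Q_v}(T-\bar T)1_{\tilde Q_v}\,\big|\,\mathcal F_v\big],\qquad W=\sum_vW_v .
\]
By \eqref{eq:diff} and \eqref{eq:CT}, altering the medium outside $\tilde Q_v$ changes $1_{Q_v}T$ by $O(N^{-\infty})$. Schur's test then gives, almost surely,
\begin{equation}\label{eq:W}
\|T-\bar T-W\|=O(N^{-\infty}),\qquad \|W\|\lessapprox1 .
\end{equation}
Each $W_v$ has mean zero. Two families of the $W_v$ are independent if their index sets are at distance greater than $2$.

\subsection{The renormalized series}

Put $S=K-K_\mu$ and $H=1+S\bar T$. Since $\bar U=1-K_\mu\bar T$, we have
\[
H=(1-K+KB_\mu)\bar U .
\]
By Lemma \ref{lm:avg} and Lax--Milgram, $\|H^{-1}\|\le C$. The propagator of our series is $\tilde S=H^{-1}S$.

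\begin{lm}\label{lm:mult}
We have
\[
\|K_\mu\|_{v,w}+\|\bar T\|_{v,w}+\|\bar U^{-1}\|_{v,w}\lessapprox\br{v-w}^{-3d},\qquad \|\tilde S\|_{v,w}\lessapprox\br{v-w}^{-d}.
\]
Let $2\le s\le N$ be a power of two. Let $\Pi$ be the orthogonal projection onto the $\C^n$-valued functions on the even lattice that are constant on each cube $sv+[0,s)^d$. Then
\[
\|(1-\Pi)\tilde S\|+\|\tilde S(1-\Pi)\|\lessapprox s/N .
\]
\end{lm}

The proof is in Appendix \ref{app:mult}. Write $P^\perp=1-\E$, acting on everything to its right, and define
\[
Z_0=1,\qquad Z_{k+1}=-\tilde SP^\perp WZ_k,\qquad Z=\sum_{k=0}^mZ_k,\qquad E=\E[WZ].
\]
The operator $E$ is Bourgain's series for the pair $(\tilde S,W)$, cut off at order $m$. We show next that $E$ decays, and then that the $Z_k$ are small.

\subsection{Discarding reducible paths}

\begin{lm}\label{lm:paths}
We have $\|E\|_{v,w}\lessapprox\br{v-w}^{-3d+\eps}$.
\end{lm}

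The cancellation used below is due to Bourgain \cite{B}; see \cite{DLP} for a coarse-grained version. The three long steps were found in \cite{KL}, and an unvisited shell is used to locate them in \cite{BL}.

\begin{proof}
The term $k=0$ vanishes. For $1\le k\le m$, expand $\E[WZ_k]$ as a sum over paths $(v_0,\dots,v_k)$ of the terms
\[
\pm\E\big[W_{v_0}\tilde SP^\perp W_{v_1}\cdots\tilde SP^\perp W_{v_k}\big].
\]
The block $(v,w)$ involves only paths with $v_0=v$ and $|v_k-w|\le1$. Each term has norm $\lessapprox\prod_j\br{v_j-v_{j+1}}^{-d}$.

Call two indices $l,l'$ \emph{in contact} if $|v_l-v_{l'}|\le2$. A path is \emph{reducible} if, for some $j<k$, no $l\le j$ is in contact with any $l'>j$. In that case the factor $P^\perp W_{v_{j+1}}\cdots$ has mean zero and is independent of all factors to its left. The projections $P^\perp$ to its left then act as the identity, and the term vanishes. It remains to show that, for fixed endpoints at distance $t$,
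\begin{equation}\label{eq:paths}
\sum_{\text{irreducible}}\ \prod_j\br{v_j-v_{j+1}}^{-d}\le C\br t^{-3d}\log^{k+1}(2+t).
\end{equation}

Let $I_R$ be the part of the sum with $R\le\max_j\br{v_j-v_{j+1}}<2R$, where $R$ is dyadic. Removing a longest step and summing the other steps from the two endpoints gives
\begin{equation}\label{eq:one}
I_R\le CR^{-d}\log^k(2R).
\end{equation}
This suffices if $t\le2k$, so assume $t>2k$.

Some open subinterval of $(0,t)$ of length $t/k$ contains none of the numbers $|v_j-v_0|$. It divides the indices into \emph{near} and \emph{far} ones. Points of different types are at distance at least $t/k>2$. Split $0,\dots,k$ into maximal runs of one type. By irreducibility, the first run is in contact with another near run, and the last run is in contact with another far run. These are four distinct runs. List them in order, and remove the step that leaves each of the first three.

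The removed steps contribute at most $Ct^{-3d}$. Four pieces remain. The outer pieces contain the fixed endpoints, and each inner piece has an index in contact with an outer piece. Fix the indices of these steps and contacts, for which there are boundedly many choices. Summing first over the inner pieces and then over the outer ones gives
\[
I_R\le Ct^{-3d}\log^k(2R).
\]
Use this bound for $R\le t^3$ and \eqref{eq:one} for $R>t^3$ to obtain \eqref{eq:paths}.
\end{proof}

\subsection{Smallness of the higher terms}

The following estimate substitutes for the small parameter $\delta$. It is proved in Appendix \ref{app:conc}.

\begin{lm}\label{lm:conc}
There is $\alpha=\alpha(d,M)\in(0,1)$ with the following property, provided $\kappa$ is small. Let $f,g$ be deterministic with $\|f\|,\|g\|\le1$. Suppose that $g$ is supported in one block and that $\|g\|_\infty\le N^{-1/2}$. Then, uniformly in $f$ and $g$,
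\[
\mathbb P\big(|(g,Wf)|>N^{-\alpha}\big)=O(N^{-\infty}).
\]
\end{lm}

Set $\gamma=\alpha/(d+1)$.

\begin{lm}\label{lm:small}
Let $f$ be a deterministic unit vector supported in one block. Then
\[
t_k:=(\E\|Z_kf\|^2)^{1/2}\lessapprox N^{-k\gamma/2}\qquad(0\le k\le m+1).
\]
Moreover, $\|E\|\lessapprox N^{-\gamma/4}$.
\end{lm}

\begin{proof}
We may assume that $f$ is supported in $Q_0$. Choose $\Pi$ in Lemma \ref{lm:mult} with $N^{1-\gamma}\le s<2N^{1-\gamma}$. The range of $\Pi$ has an orthonormal basis of normalized indicators. There are at most $CN^{\gamma d}$ of them in each block, and each is an allowed choice of $g$ in Lemma \ref{lm:conc}. For each $v$, summing the squares of the matrix entries therefore gives
\begin{equation}\label{eq:good}
\|\Pi W_v\Pi\|+\|\Pi W_vf\|\le CN^{\gamma d-\alpha}=CN^{-\gamma}
\end{equation}
outside an event of probability $O(N^{-\infty})$. Splitting $\tilde S=\tilde S(1-\Pi)+\tilde S\Pi$, we obtain $t_1\lessapprox N^{-\gamma}$.

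By Lemma \ref{lm:mult} and induction on $k$, we have almost surely
\[
\|1_{Q_v}Z_kf\|\lessapprox\br v^{-d}\log^k(2+|v|).
\]
This bound is square summable in $v$, so the exceptional events in \eqref{eq:good} are negligible:
\[
\E\|\Pi W\Pi Z_kf\|^2\le CN^{-2\gamma}t_k^2+O(N^{-\infty}).
\]
For $k\ge1$, decompose
\[
\tilde SWZ_k=\tilde S(1-\Pi)WZ_k+\tilde S\Pi W(1-\Pi)Z_k+\tilde S\Pi W\Pi Z_k .
\]
Since $Z_k$ begins with a factor $\tilde S$, Lemma \ref{lm:mult} controls the first two terms. The projection $P^\perp$ commutes with $\tilde S$ and is a contraction in mean square. Hence
\[
t_{k+1}\lessapprox N^{-\gamma}(t_k+t_{k-1})+O(N^{-\infty}),
\]
and the first claim follows by induction.

In particular $\|E\|_{v,w}\lessapprox N^{-\gamma/2}$. The geometric mean of this bound and that of Lemma \ref{lm:paths} is summable in $v-w$, because $(3d-\eps)/2>d$. Schur's test gives the second claim.
\end{proof}

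\subsection{Proof of Proposition \ref{prop:block}}

The definitions and \eqref{eq:W} give
\[
(1+KV)U=1+ST=H(1+\tilde SW)+O(N^{-\infty}),\qquad (1+\tilde SW)Z=1+\tilde SE-Z_{m+1}.
\]
Since $U_0=(1+KV)^{-1}$, it follows that
\[
UZ=U_0H(1+\tilde SE)-U_0HZ_{m+1}+O(N^{-\infty}).
\]
Multiply on the left by $V-\Sigma_0$ and take the expectation. The first term on the right disappears, because $H(1+\tilde SE)$ is deterministic and $\E[(V-\Sigma_0)U_0]=0$. On the left we use
\[
\E[VUZ]=\E[TZ]=\bar T+E+O(N^{-\infty}),\qquad \E[UZ]=1-K_\mu\E[TZ].
\]
By Lemma \ref{lm:small}, the result is
\[
\Sigma_0(\bar U-K_\mu E)=\bar T+E+\mathcal R,\qquad \sup_w\|\mathcal R1_{Q_w}\|\lessapprox N^{-m\gamma/2}.
\]
With $Y=K_\mu E\bar U^{-1}$, iterating this identity yields
\[
\Sigma_0=(\bar T+E+\mathcal R)\,\bar U^{-1}\sum_{j=0}^{2m-1}Y^j+\Sigma_0Y^{2m}.
\]
The bound $\|X\|_{v,w}\lessapprox\br{v-w}^{-3d+\eps}$ holds for $X=\bar T,E,\bar U^{-1},K_\mu$, and it is preserved under products. This takes care of all terms except those containing $\mathcal R$ and the last one. The former have blocks of norm $\lessapprox N^{-m\gamma/2}$. So does the latter, since $\|Y\|\lessapprox N^{-\gamma/4}$. \qed

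\section{Proof of Theorem \ref{thm:hidden} -- constructing the dissipative medium}\label{sec:hidden}

\subsection{Stars with one exceptional edge}

Consider the closed disc in the Riemann sphere
\[
\mathcal D=\{\zeta:\ |\zeta^{-1}+i|\le1+1/n\}.
\]
In the coordinate $1/\zeta$, its center corresponds to $\zeta=i$. The point $\zeta=\infty$ is interior, and $|\zeta|\le n$ on $\partial\mathcal D$. Let $c^j(\zeta)\in\C^n$ have $j$-th entry $\zeta$ and all other entries equal to $i$.

\begin{lm}\label{lm:star}
There are $z_0,\lambda_0\in(0,1/(n+1)]$ and $r_->0$, depending only on $d$, such that $-i(c^j(\zeta)+z)$ satisfies \eqref{eq:coercive} with $(\lambda,r)=(\lambda_0,-r_-)$ for all finite $\zeta\in\mathcal D$ and all $|z|\le z_0$.
\end{lm}

\begin{proof}
Take $j=1$ and write $c=c^1(\zeta)$, $\omega=(\zeta+z)^{-1}$ and $J=\sum_l(c_l+z)p_l$. For small $z_0$ we have $|\omega|\le4$ and $\Im\omega\le1/n+Cz_0$. Moreover,
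\[
p_1=\omega\Big(J-(i+z)\sum_{l\ge2}p_l\Big),\qquad \Im(\zeta+z)\,|\omega|^2=-\Im\omega .
\]
With $P^2=\sum_{l\ge2}|p_l|^2$, these identities give
\[
\Im\sum_l(c_l+z)|p_l|^2\ge(1-z_0)P^2-\Big(\frac1n+Cz_0\Big)\big(|J|+(1+z_0)\sqrt{n-1}\,P\big)^2 .
\]
For small $z_0$ the right side is at least $P^2/(2n)-C|J|^2$. Since $\sum_l|p_l|^2\le C(P^2+|J|^2)$, the claim follows.
\end{proof}

We also note that $-i(i+z,\dots,i+z)$ is $(\frac14,r_+)$-coercive for $|z|\le\frac14$, where $r_+=1/(4n)$. This follows from Cauchy--Schwarz.

Let $\mathcal X\subset\C^n$ be the union of $\overline{\HH}{}^n$ and the sets $c^j(\mathcal D\setminus\{\infty\})$. A \emph{test function} is a rational function on $\C^n$ that has no pole on $\mathcal X$ and is bounded there. For finite signed measures on $\mathcal X$, write $\pi\simeq\pi'$ if they give the same integral to every test function.

Fix $z\in\HH$ with $|z|\le z_0$. By Lemmas \ref{lm:inv} and \ref{lm:star}, the matrix $G^R[c+z]$ exists and is bounded, uniformly over all media $c$ whose stars lie in $\mathcal X$. Its entries are therefore test functions of each star. They depend on finitely many stars, which we may replace one at a time. So Theorem \ref{thm:hidden}(iii) holds as soon as the law $\pi$ of $c_x$ satisfies $\pi\simeq\rho^{\otimes n}$.

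\subsection{Making the density positive}

Let $\nu(dt)=dt/(\pi(1+t^2))$ be the Cauchy law. By Poisson's formula, integrating one variable of a test function against $\nu$ sets that variable equal to $i$.

Take $t_0\ge\sqrt n$ and a smooth $\psi:\R\to[0,1]$ that vanishes for $|t|\le t_0$ and equals $1$ for $|t|\ge2t_0$. Put $w=5n\int\psi\,d\nu$. We fix $t_0=t_0(d)$ so large that
\begin{equation}\label{eq:w}
nw\le\tfrac14,\qquad nw\,r_-\le\tfrac12r_+ .
\end{equation}

\begin{lm}\label{lm:null}
For each $j$ there is a positive measure $m_j$ on $c^j(\partial\mathcal D)$, of mass at most $w$, such that
\[
(\psi(c_j)-w)\,\nu^{\otimes n}+m_j\simeq0 .
\]
\end{lm}

\begin{proof}
For a test function $F$, the function $\Phi(\zeta)=F(c^j(\zeta))$ is holomorphic on $\mathcal D$, including at $\infty$. Let $d\vartheta$ be normalized arc length on $\partial\mathcal D$ in the coordinate $1/\zeta$. By the mean value property,
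\[
\int F\,d\nu^{\otimes n}=\Phi(i)=\int\Phi\,d\vartheta .
\]
For real $t$ with $|t|\ge\sqrt n$ we have $|t^{-1}+i|\le1+1/(2n)$. Hence $\Phi(t)=\int\Phi\,k_t\,d\vartheta$, where the Poisson kernel satisfies $0\le k_t\le4n+3\le5n$. It follows that
\[
\int F\,\psi(c_j)\,d\nu^{\otimes n}=\int\Phi\,\psi\,d\nu=\int\Phi\,k\,d\vartheta,\qquad k=\int k_t\,\psi(t)\,\nu(dt)\in[0,w].
\]
Let $m_j$ be the image of $(w-k)\,d\vartheta$ under $c^j$.
\end{proof}

We are free to multiply $a$ by a constant $A\ge1$. Indeed, if $(c,\lambda,r,z_0,\lambda_0)$ works for $Aa$, then $(c/A,\lambda/A,Ar,z_0/A,\lambda_0/A)$ works for $a$. Since $\rho(0)>0$, we may thus assume that $\rho>0$ on $[-2t_0,2t_0]$.

Write $\rho^{\otimes n}=f\,\nu^{\otimes n}$, and let $\theta>0$ be the minimum of $f$ on $[-2t_0,2t_0]^n$. Adding $\theta$ times the relations of Lemma \ref{lm:null}, we find
\begin{equation}\label{eq:rep}
\rho^{\otimes n}\simeq h\,\nu^{\otimes n}+\frac\theta2\,\delta_{(i,\dots,i)}+\theta\sum_jm_j,\qquad h=f+\theta\sum_j(\psi(c_j)-w)-\frac\theta2 .
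\end{equation}
At every point, either $f\ge\theta$ or some $\psi(c_j)$ equals $1$. By \eqref{eq:w}, it follows that $h\ge\theta/4$ everywhere.

\subsection{Moving the mass off the real axis}

Use the coordinates $c_j=i(1+\zeta_j)/(1-\zeta_j)$. They turn $\HH^n$ into the unit polydisc and $\nu^{\otimes n}$ into Haar measure on the torus $\{\zeta=e^{i\varphi}\}$. Since $\rho$ is a Schwartz function, $h$ is smooth on this torus.

Let $\mathcal P_\varrho$ be the Poisson operator, which multiplies the Fourier mode $k\in\Z^n$ by $\varrho^{|k|_1}$. For a test function $F$ and continuous $g$,
\begin{equation}\label{eq:poisson}
\int F(e^{i\varphi})\,\mathcal P_\varrho g(\varphi)\,d\varphi=\int F(\varrho e^{i\varphi})\,g(\varphi)\,d\varphi .
\end{equation}
Decompose
\[
h=h_0+\sum_{|k|>k_0}h_k,\qquad h_k=2|\hat h(k)|+\Re\big(\hat h(k)e^{ik\cdot\varphi}\big).
\]
For large $k_0$, the function $h_0$ is a strictly positive trigonometric polynomial. So $h_0=\mathcal P_{\varrho_0}g_0$ with $g_0>0$, for some $\varrho_0<1$. For $|k|>k_0$ we have $h_k=\mathcal P_{\varrho_k}g_k$, where
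\[
\varrho_k=2^{-1/|k|_1},\qquad g_k=2|\hat h(k)|+2\Re\big(\hat h(k)e^{ik\cdot\varphi}\big)\ge0 .
\]
By \eqref{eq:poisson}, we may replace $h\,\nu^{\otimes n}$ in \eqref{eq:rep} by the sum of the positive measures $g_k\,d\varphi$ on the tori of radii $\varrho_k$. We obtain a positive measure $\pi\simeq\rho^{\otimes n}$. It has mass one, because $1$ is a test function.

It remains to assign the marks. On the torus of radius $\varrho$ we have $\Im c_j\ge(1-\varrho)/2$ and $|c_j|\le2/(1-\varrho)$, and we take $(\lambda,r)=((1-\varrho)/4,0)$. For the point mass we take $(\frac14,r_+)$, and for the measures $m_j$ we take $(\lambda_0,-r_-)$. Then (ii) holds.

The torus with index $k\ne0$ has mass $2|\hat h(k)|=O(|k|^{-\infty})$, and $1/\lambda\le C|k|$ on it. So all moments of $1/\lambda$ are finite. Finally, $\E r\ge\theta(r_+/2-nw\,r_-)\ge0$ by \eqref{eq:w}. This proves (i) and completes the proof of Theorem \ref{thm:hidden}. \qed

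\subsection{Gaussian conductances}\label{sec:gauss}

We finish the proof of Theorem \ref{thm:smooth}. After translating and rescaling, it suffices to continue $\bar a$ across $z=0$.

Shifting the contour shows that $\mathsf s(\zeta)=\int\rho(t)(t-\zeta)^{-1}dt$ extends from $\HH$ to a bounded holomorphic function on $\Im\zeta\ge-1$. There it has the asymptotic expansion $-\sum_{k\ge0}\E[a_e^k]\zeta^{-k-1}$, which may be differentiated term by term. Put $\rho_\eta(t)=\pi^{-1}\Im\mathsf s(t-i\eta)$ for $0<\eta<1$. By the expansion, $(1+t^2)\rho_\eta$ is smooth on $\R\cup\{\infty\}$, and it tends uniformly to $(1+t^2)\rho$ as $\eta\to0$. Also, $\rho$ is the Poisson extension of $\rho_\eta$ to height $\eta$, so
\[
\int F(c)\,\rho^{\otimes n}(c)\,dc=\int F(c+i\eta)\,\rho_\eta^{\otimes n}(c)\,dc .
\]
The function $\rho_\eta$ changes sign. But for small $\eta<z_0/4$, replacing $\rho$ by $\rho_\eta$ in \eqref{eq:rep}, with the same $\theta$, still leaves $h$ strictly positive. The construction then gives a medium $c'$ satisfying (i) and (ii), with
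\[
\E\,G^R[a+z]=\E\,G^R[c'+i\eta+z]
\]
for small $z\in\HH$. Apply the argument following Proposition \ref{prop:key} to $c'$. As $i\eta$ is an interior point of the half-disc $\Omega$, the function $\bar a$ is holomorphic near $0$. \qed

\appendix

\section{Proof of Corollary \ref{cor:GF} on the averaged Green's function}

For $d\ge3$, the field $f_x=\nabla(-\Delta)^{-1}\delta_x$ lies in $\ell^2$ and satisfies $\nabla^*f_x=\delta_x$. Testing \eqref{eq:LAP} with $f_x$ and $f_y$ gives the convergence. The limit has Fourier transform $1/\mathsf m$, where $\mathsf m$ is the symbol of $\mathcal L$. By \eqref{eq:main}, we have $|\mathsf m(\xi)|\ge c|\xi|^2$, and the symbol of $\A$ lies in the H\"older class $C^{2d-1,1/2}$.

As in \cite[Appendix A]{KL}, decompose the symbol of $\nabla^\alpha G$ smoothly into pieces supported in $|\xi|\sim1/R$, with $R$ dyadic. After rescaling to unit size, such a piece has $C^{2d-1,1/2}$ norm $O(R^{2-|\alpha|})$. It therefore contributes
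\[
O\big(R^{2-d-|\alpha|}\br{x/R}^{-2d+1/2}\big).
\]
For $|\alpha|\le d+1$ we have $0<d-2+|\alpha|<2d-\frac12$, and summing over $R$ gives the derivative bounds.

Let $\mathsf m_0$ be the symbol of $-\Delta$, so that $\mathsf m-\bar a\,\mathsf m_0=O(|\xi|^4)$. Splitting the symbol of $\A$ into its first-order Taylor polynomial and a remainder, we get $|\partial^\beta(\mathsf m-\bar a\,\mathsf m_0)|\le C|\xi|^{4-|\beta|}$ for $|\beta|\le d+1$. The derivatives of $1/\mathsf m-1/(\bar a\,\mathsf m_0)$ of these orders are thus $O(|\xi|^{-|\beta|})$. Its dyadic pieces contribute $O(R^{-d}\br{x/R}^{-d-1})$, and their sum is $O(\br x^{-d})$. \qed

\section{Proof of the multiplier bounds in Lemma \ref{lm:mult}}\label{app:mult}

Here $\hat X$ is the symbol of $X$ on the dual torus of the even lattice, $|\xi|$ is the distance to the origin of that torus, and $|\beta|\le3d$. The explicit formulas for $K$ and $K_\mu$ give
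\[
|\partial^\beta\hat K_\mu|\le CN^{|\beta|},\qquad |\partial^\beta\hat S|\le C|\xi|^{-|\beta|},\qquad |\hat S|\le\frac{C\mu}{\mu+|\xi|^2}.
\]
By the argument leading to \eqref{eq:CT}, the symbol of $\bar T$ is holomorphic and $\lessapprox1$ in a strip of width $1/N$. Since $\bar U^{-1}$ and $H^{-1}$ are bounded, Cauchy's estimates and the Leibniz rule yield
\[
|\partial^\beta\hat X|\lessapprox N^{|\beta|}\quad(X=K_\mu,\bar T,\bar U^{-1}),\qquad |\partial^\beta\hat X|\lessapprox(N+|\xi|^{-1})^{|\beta|}\quad(X=\tilde S).
\]

Suppose $X$ obeys the first bound, and let $|v-w|\ge2$ and $R=N|v-w|/2$. Take a smooth $\chi$ that is supported in $(-1,1)^d$ and equals $1$ near $0$. Multiplying the kernel of $X$ by $1-\chi(x/R)$ does not affect the block $(v,w)$. It subtracts from $\hat X$ a mollification at scale $1/R$, with a mollifier whose moments of positive order vanish. By Taylor's formula, the new symbol is $\lessapprox(N/R)^{3d}$. This is the first claim.

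The part of $\tilde S$ with frequencies $|\xi|\gtrsim1/N$ is covered by the same argument. A dyadic piece with $|\xi|\sim1/R$ and $R\ge N$ has kernel $\lessapprox R^{-d}\br{x/R}^{-d-1}$. These pieces sum to $\lessapprox(N+|x|)^{-d}$, which gives the block bound for $\tilde S$.

Finally, Poincar\'e's inequality gives $\|(1-\Pi)p\|\le Cs\big\||\xi|\hat p\big\|_{L^2}$. The symbols of $\tilde S$ and $\tilde S^*$, multiplied by $|\xi|$, are bounded by $C\sqrt\mu\lessapprox1/N$. \qed

\section{Proof of Lemma \ref{lm:conc} on concentration}\label{app:conc}

Write $Ug=g-\nabla u$, where $(\mu+\nabla^*b\nabla)u=\nabla^*(Vg)$. Put $h=\nabla^*b\nabla u$. By Lemma \ref{lm:inv},
\[
\|\nabla u\|\lessapprox1,\qquad \|h\|_\infty\le\|\nabla^*(Vg)\|_\infty+\mu\|u\|\lessapprox N^{-1/2}.
\]
We first show that $\nabla u$ is pointwise small with high probability. We use Widman's hole-filling argument and treat the weights by Sobolev's inequality, as in \cite{BFO}.

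Let $\beta=1/(8d+8)$. Consider all even $y$ within distance $5N$ of the block that supports $g$, and all integers $R\in[N^\beta,N^{2\beta}]$. We have $\lambda_x^{-3d}\le\Lambda^{3d}$ and $\E\lambda_x^{-3d}\le M$. For small $\kappa$, Hoeffding's inequality shows that
\begin{equation}\label{eq:LLN}
\sum_{|x-y|\le4R}\lambda_x^{-3d}\le C(d,M)R^d\qquad\text{for all such }y\text{ and }R,
\end{equation}
outside an event of probability $O(N^{-\infty})$. Assume \eqref{eq:LLN}, and put $\mathcal E(R)=\sum_{|x-y|\le R}\lambda_x|\nabla u|_x^2$.

Choose $0\le\chi\le1$ with $\chi=1$ for $|x-y|\le2R$, $\chi=0$ for $|x-y|\ge3R$, and $|\nabla\chi|\le1/R$. Let $u_A$ be the mean of $u$ on the annulus $A=\{2R-2\le|x-y|\le3R+2\}$. Test the equation $\nabla^*b\nabla u=h$ with $\chi(u-u_A)$. Along an edge from an even site $x$ to a neighbor $x'$, this function changes by
\[
\chi(x)\big(u(x')-u(x)\big)+\big(\chi(x')-\chi(x)\big)\big(u(x')-u_A\big).
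\]
Applying \eqref{eq:G} to the first part gives
\[
\mathcal E(R)\le\frac CR\,\|\lambda^{1/2}\nabla u\|_2\,\|\lambda^{-3/2}\|_{2d}\,\|u-u_A\|_{\frac{2d}{d-1}}+\sum\chi\big(|u-u_A||h|+M|h|^2\big),
\]
where the norms are taken over $A$. The last sum is $\lessapprox R^{d+1}N^{-1/2}\le N^{-1/4}$. The Sobolev--Poincar\'e and H\"older inequalities on $A$ give
\[
\|u-u_A\|_{\frac{2d}{d-1}}\le C\|\nabla u\|_{\frac{2d}{d+1}}\le C\|\lambda^{-1/2}\|_{2d}\,\|\lambda^{1/2}\nabla u\|_2 .
\]
Both $\ell^{2d}$ norms are at most $CR^{1/2}$ by \eqref{eq:LLN}. We conclude that
\[
\mathcal E(R)-C_1\big(\mathcal E(4R)-\mathcal E(R)\big)\lessapprox N^{-1/4},
\]
where $C_1$ depends only on $d$ and $M$, and not on $\Lambda$.

Up to this error, $\mathcal E(R)\le\frac{C_1}{1+C_1}\mathcal E(4R)$. Iterating between the radii $N^\beta$ and $N^{2\beta}$ gives $|\nabla u|_y\lessapprox N^{-2\alpha}$ for some $\alpha=\alpha(d,M)\in(0,\frac1{16}]$. At the remaining sites, $Ug=O(N^{-\infty})$ by \eqref{eq:CT}. Thus $\|Ug\|_\infty\lessapprox N^{-2\alpha}$ when \eqref{eq:LLN} holds, while $\|Ug\|_\infty\lessapprox1$ always.

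We now use the moment form of the Efron--Stein inequality \cite[Theorem 2]{BBLM}. For a bounded function $X$ of independent variables and $q\ge2$, it gives
\[
\|X-\E X\|_{L^q}\le C_q\Big\|\Big(\sum_x(\osc_xX)^2\Big)^{1/2}\Big\|_{L^q}.
\]
(Countably many variables are allowed, by conditioning on finitely many and using martingale convergence.) For $X=(g,Tf)$, the square root is $\lessapprox\|Ug\|_\infty$ by \eqref{eq:osc}. The power of $\Lambda$ lost here does not depend on $q$. For small $\kappa$ we therefore have $\|X-\E X\|_{L^q}\le C_qN^{-3\alpha/2}$ for every $q$. Markov's inequality and \eqref{eq:W} finish the proof. \qed

\end{document}
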